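\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bc}{{\mathbf c}}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\begin{document}

\title{Distance-regular graphs with\\ classical parameters and $\alpha=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\G$ denote a distance-regular graph with classical parameters
$(D,q,\alpha,\beta)$. Assume that $\alpha=0$ and that $\G$ is not bipartite.
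We show that if $D$ exceeds an absolute constant, then $\G$ is a Hamming graph,
a Doob graph, or a dual polar graph. Nothing is assumed about $q$, about $\beta$,
or about the local structure of $\G$. Consequently, for $q\ge 2$ and large $D$
such a graph exists only if $q$ is a prime power and $\beta$ is one of
$q^{1/2},q,q^{3/2},q^2$. The proof has two parts. A Diophantine argument with
the eigenvalue multiplicities shows that $\beta=q^{o(D)}$. A geometric argument
in an ultraproduct then shows that $\G$ is a near polygon.
\end{abstract}

\section{Introduction}

Bannai and Ito \cite{BI} proposed to classify the $Q$-polynomial distance-regular
graphs of large diameter; see \cite[Section~18.1]{DKT}. The subconstituent algebra
$T$ of \cite{Talg} is one of the main tools in this program. Terwilliger and
\v{Z}itnik \cite{TZ} showed that for a graph of $q$-Racah type, $T$ is a
homomorphic image of the universal Askey-Wilson algebra, provided that the
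irreducible $T$-modules are thin. Results of this kind lead to two questions. Which
$Q$-polynomial graphs actually occur, and when is thinness automatic?
In this paper we answer both questions for one branch of the classification.

We first describe this branch. Write $[i]=1+q+\cdots+q^{i-1}$.
A distance-regular graph $\G$ of diameter $D\ge3$ has {\em classical parameters}
$(D,q,\alpha,\beta)$ whenever its intersection numbers satisfy
\[
c_i=[i]\,(1+\alpha[i-1]),\qquad b_i=([D]-[i])(\beta-\alpha[i])\qquad(0\le i\le D).
\]
Such a graph is $Q$-polynomial, and $q$ is an integer
\cite[Corollary~8.4.2, Proposition~6.2.1]{BCN}. (Our $q$ is not the
$q$ of \cite{TZ}.) We consider the case $\alpha=0$. Here $a_i=(\beta-1)c_i$, so $\G$ is
bipartite exactly when $\beta=1$. Our main result is the following.

\medskip\noindent
{\em There exists an absolute constant $D_0$ such that every non-bipartite
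distance-regular graph with classical parameters $(D,q,0,\beta)$ and $D\ge D_0$ is a
Hamming graph, a Doob graph, or a dual polar graph.}
\medskip

We now recall the earlier work. The case $q=1$ is due to Egawa \cite{Egawa}.
For $q\ge2$ the conclusion is known if $\G$ has no induced $K_{2,1,1}$, by the
work of Cameron \cite{Cameron} and of Brouwer and Wilbrink \cite{BW}; we use this
result. Ivanov and Shpectorov \cite{IS} characterized the unitary dual polar graphs with
$\beta=q^{1/2}$ by their parameters. Qiao and Koolen \cite{QK} characterized
the dual polar graphs under geometric hypotheses. The results of Metsch \cite{Metsch}
apply when $\beta$ is sufficiently large in terms of $D,q,\alpha$. For further
restrictions on classical parameters see \cite{GV,JV}. In our theorem
$q$ and $\beta$ are arbitrary and may grow with $D$, so it excludes at once all the
parameter sets that do not belong to a known graph. The conclusion fails for bipartite graphs, because of
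the Hemmeter graphs \cite[Section~9.4]{BCN} and the graphs recently found by
Qiao, Xia, Ge and Koolen \cite{QXGK}. Our proof uses compactness, and we do not
compute $D_0$.

To bound $\beta$ we use an auxiliary polynomial, in the manner of Thue and Siegel.
To make precise the idea of a vertex in general position we use the coarse
pseudofinite dimension of Hrushovski \cite{Hr}, which Bays and Breuillard \cite{BB} have used
to extract projective geometries from other combinatorial problems.
Our rotations are modeled on the projectivities of a generalized quadrangle,
and the proof of Lemma~\ref{lem:moves} adapts the construction of quads by Shult and
Yanushka \cite{SY}.

The paper is organized as follows. Section~2 contains background. In Section~3
we bound $\beta$. In Section~4 we pass to an ultraproduct of counterexamples. In
Sections~5 and~6 we show that its local graphs are governed by a group $N$, on which
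the multiplicative group of a field acts. In Section~7 we describe the induced
subgraphs $K_{2,1,1}$ in terms of $N$. In Section~8 we obtain our main results.
In Section~9 we apply them to the subconstituent algebra.

\section{Background on distance-regular graphs}

For the basic theory we refer to \cite{BCN,DKT}. We write $\partial$ for distance,
$x\sim y$ for adjacency, $\G_i(x)$ for the set of vertices at distance $i$ from
$x$, and $\G(x)=\G_1(x)$. For distinct vertices $x,y$ define
$\G(x,y)=\G(x)\cap\G(y)$. For $\partial(x,w)=3$ define $C(x,w)=\G(x)\cap\G_2(w)$.

Throughout this section $\G$ has classical parameters $(D,q,0,\beta)$ with
$D\ge3$, $q\ge2$, $\beta\ge2$. Thus $\beta$ is an integer, and
\begin{equation}\label{eq:par}
c_i=[i],\qquad a_i=(\beta-1)[i],\qquad k=b_0=\beta[D].
\end{equation}
Call an edge $xy$ {\em bad} whenever $\G(x,y)$ is not a clique.

\begin{theorem}{\rm\cite[Theorems~6.4.1, 9.4.4]{BCN}.}\label{thm:np}
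If $\G$ has no bad edge, then $\G$ is a dual polar graph.
\end{theorem}

\begin{lemma}\label{lem:div}
For $1\le j\le D/2$, the integer $\beta+q^j$ divides
$q^{j(j+1)}\prod_{h=-j}^{j-1}(q^{D+h}-1)$.
\end{lemma}

\begin{proof}
By \cite[Theorem~8.4.3]{BCN}, the multiplicity $m_j$ of the eigenvalue
$\beta[D-j]-[j]$ satisfies
\[
m_j\prod_{i=1}^j[i](\beta+q^i)=q^j\beta^j(1+\beta q^{D-2j})
\prod_{i=1}^{j-1}(1+\beta q^{D-i})\prod_{i=0}^{j-1}[D-i].
\]
Reduce this equation modulo $\beta+q^j$.
\end{proof}

\begin{lemma}\label{lem:bal}
Let $\partial(x,w)=3$ and $s\in C(x,w)$. Then
$|\G_2(s)\cap C(w,x)|=q\,|\G(s)\cap C(x,w)|$.
\end{lemma}

\begin{proof}
The dual eigenvalues of $\G$ have the form $\xi+\zeta q^{-i}$ with $\zeta\ne0$
\cite[Corollary~8.4.2]{BCN}. So the balanced set condition \cite[Theorem~3.3]{Tineq} gives
\[
\sum_{y\in C(x,w)}q^{-\partial(s,y)}-\sum_{u\in C(w,x)}q^{-\partial(s,u)}
=q\bigl(q^{-\partial(s,x)}-q^{-\partial(s,w)}\bigr).
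\]
Put $n_1=|\G(s)\cap C(x,w)|$ and $n_2=|\G_2(s)\cap C(w,x)|$. The two sums are
$1+n_1q^{-1}+(q^2+q-n_1)q^{-2}$ and $(q+1)q^{-1}+n_2q^{-2}+(q^2-n_2)q^{-3}$.
The right side is $1-q^{-1}$. Hence $n_2=qn_1$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $S\subseteq\G(x)$ induce a regular subgraph of valency $\beta-1$, and let
$u\in\G_2(x)$. Then $|S|\ge\beta\,|S\cap\G(u)|$.
\end{lemma}

\begin{proof}
By (\ref{eq:par}), $\{(-\beta)^{-i}\}_{i=0}^D$ is the cosine sequence of the eigenvalue $-[D]$.
So there are vectors $\hat y$ in a Euclidean space with
$\langle\hat y,\hat z\rangle=(-\beta)^{-\partial(y,z)}$. One checks that
$|S|\beta^{-1}\hat x+\sum_{y\in S}\hat y$ has norm $0$. Taking its inner product with
$\hat u$ gives $|S\cap\G_2(u)|=(\beta-1)|S\cap\G(u)|$.
\end{proof}

\section{A bound on $\beta$}

In this section we use only Lemma~\ref{lem:div}.

\begin{theorem}\label{thm:beta}
For each $\eps>0$ there exists $D_\eps$ with the following property. Every distance-regular graph
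with classical parameters $(D,q,0,\beta)$, $q\ge2$, $D\ge D_\eps$ satisfies $\beta<q^{\eps D}$.
\end{theorem}

\begin{proof}
Suppose there is a sequence of such graphs with $D\to\infty$ and $\beta\ge q^{\eps D}$.
Below, $O(1)$ denotes a constant that does not depend on the term of the sequence.
For $j\ge1$ and $-j\le h<j$ define
\[
g_{j,h}=\gcd(\beta+q^j,\;q^{D+h}-1).
\]
By Lemma~\ref{lem:div}, $\beta\le q^{O(1)}\prod_hg_{j,h}$ for each fixed $j$. Passing
to a subsequence, we may assume that all the limits
\[
\gamma=\lim\frac{\log\beta}{\log q^D},\qquad w_{j,h}=\lim\frac{\log g_{j,h}}{\log q^D}
\]
exist. We have $0\le w_{j,h}\le1$ and
\begin{equation}\label{eq:row}
\eps\le\gamma\le\sum_{h=-j}^{j-1}w_{j,h}\qquad(j\ge1).
\end{equation}
In particular $\gamma\le2$. By the Cauchy--Schwarz inequality
$\sum_hw_{j,h}^2\ge\gamma^2/(2j)$. The harmonic series diverges, so we can fix $J$ such that
$S=\sum_{j\le J}\sum_hw_{j,h}^2$ exceeds $9$.

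We first show that the point $(\beta,q^D)$ lies on a curve of bounded degree.
Fix a large integer $M$. Put $m_{j,h}=\lfloor Mw_{j,h}\rfloor$ for $j\le J$, and
$d=\lfloor M\sqrt S\rfloor$. Let $t$ be an indeterminate. Since
$\sum m_{j,h}(m_{j,h}+1)/2\le M^2S<(d+1)^2$, there is a nonzero polynomial $P(X,Y)$
over $\Q(t)$, of degree at most $d$ in each variable, that vanishes to order at
least $m_{j,h}$ at $(-t^j,t^{-h})$ for all $j\le J$ and all $h$. Scale $P$ so that its coefficients lie in
$\Z[t]$ and have no common root. Setting $t=q$ gives a nonzero
$P_q\in\Z[X,Y]$ whose coefficients have absolute value at most $q^{O(1)}$.

The integer $g_{j,h}$ is coprime to $q$, and
\begin{equation}\label{eq:cong}
(\beta,q^D)\equiv(-q^j,q^{-h})\pmod{g_{j,h}}.
\end{equation}
So $g_{j,h}^{m_{j,h}}$ divides $P_q(\beta,q^D)$. For $(j,h)\ne(j',h')$ the number
$\gcd(g_{j,h},g_{j',h'})$ is at most $q^{O(1)}$, since it divides both $q^j-q^{j'}$ and
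$q^{|h-h'|}-1$. Therefore, if $P_q(\beta,q^D)\ne0$ then
\[
\prod g_{j,h}^{m_{j,h}}\le q^{O(1)}\beta^dq^{Dd}.
\]
If this holds infinitely often, then $MS-\sum_{j\le J}\sum_h w_{j,h}\le3M\sqrt S$. This is false for
large $M$, because $S>9$. So $P_q(\beta,q^D)=0$ for all large $D$.

Let $R\in\Z[X,Y]$ be an irreducible factor of $P_q$ with $R(\beta,q^D)=0$. By Gelfond's lemma
\cite[Lemma~1.6.11]{BG}, its coefficients have absolute value at most $q^B$ for a constant $B$.
Fix any pair $(j,h)$ with $w_{j,h}>0$, where now $j$ may exceed $J$. By (\ref{eq:cong}), the
numerator of $R(-q^j,q^{-h})$ is divisible by $g_{j,h}$. Its absolute value is at most
$q^{O(1)}$. Hence
\begin{equation}\label{eq:oncurve}
R(-q^j,q^{-h})=0\qquad\mbox{for all large }D.
\end{equation}
In (\ref{eq:oncurve}), two distinct monomials occurring in $R$ must take values whose ratio is
bounded above and below by $((d+1)^2q^B)^{\pm1}$ in absolute value. So $(j,h)$ lies on one of finitely many
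lines $sj-rh=c$, where $r,s,c$ are integers, $(r,s)\ne(0,0)$, $|r|,|s|\le d$, and $|c|$ is bounded in
terms of $B$ and $d$. By (\ref{eq:row}) there is such a pair $(j,h)$ for every $j$.
So one of the lines contains infinitely many of these pairs. For this line we may take
$\gcd(r,s)=1$ and $r>0$. We have $|s|\le r$, since $|h|\le j$.

The corresponding points $(-q^j,q^{-h})$ lie on the irreducible curve
$(-X)^sY^r=q^c$. By (\ref{eq:oncurve}) and B\'ezout's theorem, for large $D$ this is the
curve $R=0$. Thus
\begin{equation}\label{eq:torus}
(-\beta)^sq^{Dr}=q^c,
\end{equation}
and so $s\gamma+r=0$. Moreover, by (\ref{eq:oncurve}) each $j$ admits at most one $h$ with
$w_{j,h}>0$. So $\gamma\le1$ by (\ref{eq:row}). Together with $|s|\le r$ this gives
$r=1$ and $s=-1$. Now the left side of (\ref{eq:torus}) is negative, a contradiction.
\end{proof}

\section{Vertices in general position}

From here through the proof of Theorem~\ref{thm:nobad}, we assume that there is a sequence of graphs
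as in Section~2, each with a bad edge, such that $D\to\infty$. We let $\G$ denote their
ultraproduct with respect to a nonprincipal ultrafilter. Thus $q,\beta,k$ and the sizes
of internal sets are nonstandard integers. For internal sets the results of Section~2 and the
pigeonhole principle remain valid. By Theorem~\ref{thm:beta},
$\log(q\beta)/\log k$ is infinitesimal.

We use a countable language that contains adjacency and is closed under the following
operation: for each definable family of sets $Y_\bb$ and each rational $r$, the condition
$|Y_\bb|\le k^r$ is named by a predicate. The structure $\G$ is $\aleph_1$-saturated. Let $W$
denote the set of vertices that lie on a bad edge.

\begin{definition}
Let $\ba,\bb$ denote finite tuples of vertices. Define $\delta(\ba/\bb)$ to be the
infimum of the standard part of $\log|Y|/\log k$, over the $\bb$-definable sets $Y$ containing $\ba$.
Define $\delta(\ba)$ in the same way, using the sets $Y$ definable without parameters and
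replacing $|Y|$ by $|Y|/|W|$. Call a vertex $x$ {\em typical} whenever $x\in W$ and $\delta(x)=0$.
\end{definition}

By saturation, a nonempty $\bb$-definable set $Y$ of finite dimension contains an element $\ba$ for
which $\delta(\ba/\bb)$ is the standard part of $\log|Y|/\log k$. Similarly a typical vertex exists. We work in the
connected component of a typical vertex, where all the values of $\delta$ are finite. We have
$\delta(\ba/\bb,\bc)\le\delta(\ba/\bb)$, and
\begin{equation}\label{eq:add}
\delta(\ba,\bb/\bc)=\delta(\ba/\bc)+\delta(\bb/\ba,\bc),\qquad
\delta(\ba,\bb)=\delta(\ba)+\delta(\bb/\ba).
\end{equation}
These facts are standard \cite{Hr}, \cite[Section~2]{BB}. We recall the proof of (\ref{eq:add}),
which is not affected by the factor $|W|$. Suppose $\ba\in Y$ and $\bb\in Y'_\ba$ with $|Y'_\ba|\le k^r$.
Then $(\ba,\bb)$ lies in a definable set of size at most $|Y|k^r$. Conversely, suppose $(\ba,\bb)\in P$,
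and the fiber of $P$ over $\ba$ has size in $(k^r,k^{r+\eps}]$. Then $\ba$ lies in the definable set of
tuples whose fiber is larger than $k^r$, and this set has size at most $|P|k^{-r}$.

Let $\cl(\bb)$ denote the set of vertices $v$ with $\delta(v/\bb)=0$. By (\ref{eq:add}), $\cl$ is a closure
operator, and adjoining elements of $\cl(\bb)$ to $\bb$ does not change $\delta(\,\cdot\,/\bb)$. Call
$\ba,\bb$ {\em independent over} $\bc$ whenever $\delta(\ba/\bb,\bc)=\delta(\ba/\bc)$. This relation is
symmetric. A neighbor $y$ of $x$ satisfies $\delta(y/x)\le1$. We call it a {\em generic} neighbor whenever
$\delta(y/x)=1$. For a tuple $\bc$ containing $x$, we call it {\em generic over} $\bc$ whenever $\delta(y/\bc)=1$.
Such neighbors exist for every $\bc$. We use the next lemma constantly, often without comment.

\begin{lemma}\label{lem:cl}
The following {\rm (i)--(iii)} hold.
\begin{itemize}
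\item[{\rm(i)}] Let $\partial(a,b)=i\ge1$. Each neighbor of $a$ within distance $i$ of $b$ lies in $\cl(a,b)$.
In particular $\G(a,b)\subseteq\cl(a,b)$.
\item[{\rm(ii)}] A vertex outside $\cl(\bc)$ has at most one neighbor in $\cl(\bc)$.
\item[{\rm(iii)}] If $\ba,\bb$ are independent over $\bc$, then $\cl(\ba,\bc)\cap\cl(\bb,\bc)=\cl(\bc)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) There are only $a_i+c_i=\beta[i]$ such neighbors. (ii) By (i).
(iii) For $v$ in the intersection,
$\delta(\ba/\bc)=\delta(v/\bc)+\delta(\ba/v,\bc)\ge\delta(v/\bc)+\delta(\ba/\bb,\bc)$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\partial(a,b)=i\in\{1,2\}$ and $w\in\G(b)\setminus\cl(a,b)$. Then $\partial(a,w)=i+1$. Let
$c\in\G(w)\cap\G_2(a)$ with $c\ne b$. Then either $c$ has exactly one neighbor in $\G(a,b)$, or
else $i=1$ and $c\sim b$.
\end{lemma}

\begin{proof}
The first assertion holds by Lemma~\ref{lem:cl}(i). Let $z\in\G(a,b)$. Then $\partial(z,w)=2$.
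Each of the $q$ vertices $c\in\G(z,w)\setminus\{b\}$ is outside $\cl(a,b)$, since $w\in\G(b,c)$. So $z$ is
the only neighbor of $c$ in $\cl(a,b)$, and $c\in\G_2(a)$. For $i=2$ we obtain $q(q+1)=c_3-1$ distinct
vertices, and these are all the candidates for $c$. For $i=1$ we obtain $q(\beta-1)$ vertices. The $\beta-1$ vertices of
$\G(b,w)$ also lie outside $\cl(a,b)$ and in $\G_2(a)$. The total is $a_2$.
\end{proof}

By a {\em quadrangle} $(x,y,u,t)$ we mean four distinct vertices with $x\sim y\sim u\sim t\sim x$.

\begin{lemma}\label{lem:spread}
Let $(x,y,u,t)$ be a quadrangle with $t\notin\cl(x,y)$. If $xy$ is bad, then so is $tu$.
\end{lemma}

\begin{proof}
Suppose $\ell=\{t,u\}\cup\G(t,u)$ is a clique. It has $a_1+2$ vertices, so a vertex outside $\ell$ has
at most one neighbor in $\ell$. We have $u\notin\cl(x,y)$, since $t\in\G(x,u)$. The only neighbors of $t$ and $u$
in $\cl(x,y)$ are $x$ and $y$ respectively. So $\ell$ is disjoint from $\cl(x,y)$, and each $z'\in\G(t,u)$ is
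adjacent to neither $x$ nor $y$. By Lemma~\ref{lem:count}, $z'$ has a unique neighbor $z\in\G(x,y)$. The map
$z'\mapsto z$ is injective, and hence bijective. Let $z_1,z_2\in\G(x,y)$ be distinct. The same argument for
the quadrangle $(x,z_1,z_1',t)$ shows that $z_2'$ has a neighbor in $\G(x,z_1)\subseteq\cl(x,y)$. This neighbor must be
$z_2$. So $\G(x,y)$ is a clique.
\end{proof}

\begin{lemma}\label{lem:typ}
The following {\rm (i), (ii)} hold.
\begin{itemize}
\item[{\rm(i)}] Let $y$ be a generic neighbor of a typical vertex $x$. Then $y$ is typical, and $x$ is a generic neighbor of $y$.
\item[{\rm(ii)}] Some typical vertex $x$ has a generic neighbor $y$ such that $xy$ is bad.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Among the vertices $z$ with $xz$ bad, choose one for which $\delta(z/x,y)$ is maximal. Then $y,z$ are
independent over $x$, so $y\notin\cl(x,z)$. By Lemma~\ref{lem:spread}, $y\in W$. So $\delta(y)\le0$. The result
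follows from $\delta(y)+\delta(x/y)=\delta(x,y)=1$.

(ii) Let $x$ be typical and $xy$ bad. Take $t\in\G(x)$ generic over $x,y$, and $u\in\G(y,t)\setminus\{x\}$. Then
$t$ is typical and $tu$ is bad. If $\delta(u/t)=1$ we are done. Otherwise
$\delta(t,u)<1\le\delta(x,y,u,t)$ and $y\in\cl(x,u)$, so $x\notin\cl(t,u)$. Pick
$y'\in\G(x,u)\setminus\{y,t\}$. By Lemma~\ref{lem:spread}, $xy'$ is bad. Also $y'$ is a generic neighbor of $x$, because
$u$, and hence $t$, lies in $\cl(x,y,y')$.
\end{proof}

\section{Transports and rotations}

For an edge $xy$, let $M(x,y)$ denote the smallest set of vertices that contains $x,y$ and contains $\G(a,b)$
whenever it contains $a\ne b$. We have $M(x,y)\subseteq\cl(x,y)$. If $xy$ is not bad then $M(x,y)$ is a
clique. In general it could be very large.

\begin{lemma}\label{lem:transport}
Let $(x,y,u,t)$ be a quadrangle with $t\notin\cl(x,y)$ and $x\notin\cl(t,u)$. Then the edges between
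$M(x,y)$ and $M(t,u)$ form a perfect matching. This matching is a graph isomorphism $M(x,y)\to M(t,u)$
that sends $x\mapsto t$ and $y\mapsto u$.
\end{lemma}

\begin{proof}
Put $U=\cl(x,y)$ and $U'=\cl(t,u)$. Call $a\in U\setminus U'$ and $a'\in U'\setminus U$ {\em partners} whenever
$a\sim a'$. Partners are unique by Lemma~\ref{lem:cl}(ii). The pairs $x,t$ and $y,u$ are partners.

Let $a,b$ have partners $a',b'$. If $\partial(a',b')>\partial(a,b)$, then $a$ is a neighbor of $a'$ within
distance $\partial(a',b')$ of $b'$, so $a\in U'$. By this and symmetry, $\partial(a',b')=\partial(a,b)$.

Now let $a\neq b$ and $c\in\G(a,b)$. Then $c\in U$, so $c$ is not equal or adjacent to $a'$ or $b'$. By
Lemma~\ref{lem:count} applied to $a',b'$ with $w=b$, the vertex $c$ has a neighbor $c'\in\G(a',b')$. We have
$c\notin U'$ since $a\in\G(c,a')$, and $c'\notin U$ since $a'\in\G(a,c')$. So $c,c'$ are partners. The same holds with the
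two sides exchanged, and the result follows.
\end{proof}

We call the above isomorphism a {\em transport}.

\begin{note}\label{note:int}
The set $M(x,y)$ is a countable union of sets that are uniformly definable in $x,y$. The transports, and the maps
that we compose from them in this section and the next, therefore have graphs that are countable unions of internal sets. By saturation,
such a map is internal on each internal subset of its domain. For this reason all the sets that we count below are
internal.
\end{note}

From now on $x$ denotes a typical vertex. The definitions below are made at $x$, and they apply equally at any
other typical vertex.

\begin{definition}
For a generic neighbor $y$ of $x$, define
\[
K(x,y)=\{z\in\G(x)\;|\;M(x,z)=M(x,y)\}.
\]
We call this set a {\em direction}. By a {\em block} we mean a vertex $u\in\G_2(x)$ with $\delta(u/x)=2$. The
{\em points} of $u$ are the $q+1$ vertices of $\G(x,u)$.
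\end{definition}

If $z\in K(x,y)$ then $\cl(x,z)=\cl(x,y)$. So the directions partition the generic neighbors of $x$, and it makes
sense to say that some directions are {\em independent} over $x$. Each direction is a union of connected components of the
subgraph $\G(x)$.

Let $y,t$ be distinct points of a block $u$. Then $\cl(x,u)=\cl(x,y,t)$, so $y,t$ are independent generic
neighbors of $x$. By Lemma~\ref{lem:typ}(i), all four vertices of the quadrangle $(x,y,u,t)$ are typical. By
(\ref{eq:add}), each of them is a block at the opposite vertex, and the transport $M(x,y)\to M(t,u)$ is defined.
Conversely, two independent generic neighbors $y,t$ of $x$ lie on exactly $q$ blocks, namely the vertices of
$\G(y,t)\setminus\{x\}$.

\begin{definition}
Let $y,y',t$ be distinct points of a block $u$. The composite of the transports
\[
M(x,y)\longrightarrow M(t,u)\longrightarrow M(x,y')
\]
is called a {\em rotation} of $u$, with {\em center} $K(x,t)$. It fixes $x$ and sends $y\mapsto y'$. A vertex
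$u'\in K(t,u)$ is called a {\em move} of $u$, with center $K(x,t)$.
\end{definition}

A move $u'$ is again a block. Its points are $t$ and the images of $u'$ under the $q$ transports
$M(t,u)\to M(x,y)$. So $u'$ meets the same directions as $u$, and has the same rotations with center $K(x,t)$.
By choosing $u'$ we can replace one given point $y\ne t$ by any vertex of $K(x,y)$; the remaining points are then
determined by the rotations.

\begin{lemma}\label{lem:moves}
Suppose two blocks both meet two given distinct directions. Then they are connected by a finite sequence of moves. In particular,
they meet the same $q+1$ directions.
\end{lemma}

\begin{proof}
After two moves we may assume that the blocks $u_1\ne u_2$ have two common points $y_0,y_1$. Since $\beta\ge2$, there
exists $u_1'\in\G(y_1,u_1)$, and this is a move of $u_1$. The vertex $y_0$ is a block at $y_1$ with points $u_1,u_2$. The
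transport $M(y_1,u_1)\to M(u_2,y_0)$ sends $u_1'$ to a vertex $u_2'\in\G(y_0,u_2)$, and this is a move of $u_2$. Thus
$u_2'\in\G(u_1')\cap\G_2(x)$. As $t$ runs over the points of $u_1'$, the sets $\G(t,u_1')$ are disjoint, since these
points are pairwise independent over $u_1'$. They consist of moves of $u_1'$, and together they have $a_2$ elements. So they cover
$\G(u_1')\cap\G_2(x)$, and $u_2'$ is a move of $u_1'$.
\end{proof}

By the {\em line} through two independent directions we mean the set of directions in Lemma~\ref{lem:moves}.

\section{Coordinates for the local graph}

In this section we identify the directions with a group, and describe the blocks by functions.

\begin{lemma}\label{lem:plane}
The following {\rm (i), (ii)} hold.
\begin{itemize}
\item[{\rm(i)}] Let $w\in\G_3(x)$ with $\delta(w/x)=3$. Then the vertices of $C(w,x)$ are blocks, and they are the
lines of a projective plane of order $q$ on $C(x,w)$.
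\item[{\rm(ii)}] Let $y_0,y_1,y_2$ be independent generic neighbors of $x$. For $i=0,1$ let $u_i$ be a block through
$y_i,y_2$. Then each of the $q$ vertices $w\in\G(u_0,u_1)\setminus\{y_2\}$ is as in {\rm(i)}. Each block through $y_0,y_1$ is
adjacent to exactly one of these vertices $w$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $u\in C(w,x)$. Then $u\in\cl(x,w)$, so $\delta(u/x)=2$ and $\delta(w/x,u)=1$. By Lemma~\ref{lem:count}, every other
vertex of $C(w,x)$ has exactly one point in common with $u$. There are $q^2+q+1$ points and as many blocks. Each block has
$q+1$ points and each point is on $q+1$ blocks. So we have a projective plane.

(ii) We have $w\notin\cl(x,u_0)$, since $u_1\in\G(y_2,w)$. So $\partial(x,w)=3$. Also $y_0,y_1,y_2\in\cl(x,w)$, so
$\delta(w/x)=3$. By (i), $w$ is adjacent to a unique block $u$ through $y_0,y_1$. Suppose two choices of $w$ give the same
$u$. Then $u\in\cl(u_0,u_1)$, so $\cl(u_0,u_1)$ contains $y_0,y_1$ and hence $x$. This is impossible, since
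$\delta(u_0,u_1)\le2$ and $\delta(x,u_0,u_1)=3$. So $w\mapsto u$ is a bijection.
\end{proof}

\begin{lemma}\label{lem:space}
Four independent directions lie in a $3$-dimensional projective space whose points are directions and whose lines are
lines. It is the projective space of a $4$-dimensional vector space $V$ over an internal field $F$ with $|F|=q$.
Any two or three linearly independent vectors give independent directions.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:plane}, three independent directions span a projective plane of directions. Any three noncollinear
points of $C(x,w)$ are independent, since $w$ is a common neighbor of two blocks that they determine. Let
$K_0,\dots,K_3$ be independent, let $\Pi$ be the plane spanned by $K_0,K_1,K_2$, and let $\mathcal P$ be the union of the lines
joining $K_3$ to $\Pi$. Any two points of $\mathcal P$ lie in a plane spanned by $K_3$ and two points of $\Pi$, and this plane is contained
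in $\mathcal P$. If three points of $\mathcal P$ lie in no such plane, then they project from $K_3$ onto three noncollinear
points of $\Pi$, and so they are independent. Thus every triangle of $\mathcal P$ spans a projective plane. By the Veblen--Young
theorem, $\mathcal P$ is a Desarguesian projective space. The plane $\Pi$ is isomorphic to an internal plane $C(x,w)$ of
order $q$. By Wedderburn's theorem in the factors of the ultraproduct, its coordinate ring is a field.
\end{proof}

\begin{lemma}\label{lem:rot}
Consider the rotations as maps between directions.
\begin{itemize}
\item[{\rm(i)}] A rotation that sends $y\mapsto y'$ depends only on $y$, $y'$ and its center.
\item[{\rm(ii)}] Let $y_0,y_1,y_2$ be independent generic neighbors of $x$. Consider rotations $\rho_{01},\rho_{02},\rho_{21}$,
where $\rho_{ij}$ sends $y_i\mapsto y_j$. If their centers are collinear, then $\rho_{01}=\rho_{21}\rho_{02}$.
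\end{itemize}
\end{lemma}

\begin{proof}
Take $w$ as in Lemma~\ref{lem:plane}(ii), and a block $u_*\in C(w,x)$ that contains none of $y_0,y_1,y_2$. Let $w'\in K(u_*,w)$.
Then $w'$ is generic over $x,u_*$, so Lemma~\ref{lem:plane}(i) applies to $w'$. Let $u\in C(w,x)\setminus\{u_*\}$ meet $u_*$ in the point $t$.
The vertex $w$ is a block at $t$. The transport $M(u_*,w)\to M(t,u)$ sends $w'$ to a move $u'$ of $u$, and the points of $u'$ lie in $C(x,w')$.

Let $y_i(w')$ denote the unique point of $C(x,w')$ in the direction of $y_i$. If $u$ contains $y_i$, then $y_i(w')$ is a point
of $u'$. So $w'\mapsto y_i(w')$ is a bijection $K(u_*,w)\to K(x,y_i)$. If $u$ contains $y_i$ and $y_j$, then the rotation of $u$
with center $K(x,t)$ sends $y_i(w')\mapsto y_j(w')$. This proves (ii) when the three rotations belong to blocks in $C(w,x)$.

To obtain (i), let $y_0,y_1$ and a center be given. Choose $y_2$ and the blocks $u_0,u_1$ of Lemma~\ref{lem:plane}(ii). In the plane of
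directions, choose a line through the center that avoids the directions of $y_0,y_1,y_2$. This determines $\rho_{02}$ and
$\rho_{21}$. As $w$ varies we obtain every block through $y_0,y_1$, and its rotation is always $\rho_{21}\rho_{02}$. This proves (i), and
with it (ii) in general.
\end{proof}

Fix $V$ as in Lemma~\ref{lem:space}. For nonzero $v\in V$ let $K_v$ denote the corresponding direction.

\begin{lemma}\label{lem:N}
There exist a group $N$, an action $a\mapsto a[\lambda]$ of $F^*$ on $N$ by automorphisms, and for each nonzero $v\in V$ a regular
right action $(y,a)\mapsto y\circ_va$ of $N$ on $K_v$, such that {\rm (i), (ii)} hold.
\begin{itemize}
\item[{\rm(i)}] $y\circ_{\lambda v}a[\lambda]=y\circ_va$.
\item[{\rm(ii)}] For $y\in K_v$ and $y'\in K_{v'}$, the map $y\circ_va\mapsto y'\circ_{v'}a$ is a composite of rotations. If $v,v'$ are
linearly independent, it is the rotation with center $K_{v-v'}$ that sends $y\mapsto y'$.
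\end{itemize}
\end{lemma}

\begin{proof}
Call a pair $f=(y,v)$ with $y\in K_v$ a {\em frame}. For frames $f=(y,v)$, $f'=(y',v')$ with $v,v'$ independent, let
$\theta(f,f')$ be the rotation in (ii). Then $\theta(f',f)=\theta(f,f')^{-1}$. By Lemma~\ref{lem:rot}(ii),
\begin{equation}\label{eq:cocycle}
\theta(f,f'')=\theta(f',f'')\,\theta(f,f')
\end{equation}
whenever the three vectors are independent. For arbitrary $f,f'$ define $\theta(f,f')=\theta(f_0,f')\theta(f,f_0)$, where the
vector $v_0$ of $f_0$ is outside $\langle v,v'\rangle$. Two choices $f_0,f_1$ give the same result. Indeed, by (\ref{eq:cocycle}) each gives the same
result as a frame whose vector is outside $\langle v,v',v_0\rangle\cup\langle v,v',v_1\rangle$. Since $\dim V=4$, one auxiliary frame serves
for any three frames. So (\ref{eq:cocycle}) holds for all frames.

The map $\theta=\theta(f,f')$ does not change if $v,v'$ are multiplied by a common scalar, or if $y,y'$ are replaced by $z,\theta(z)$.
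These statements hold for rotations, and hence for their composites. Fix a frame $o=(y_*,v_*)$. It follows that
$N=\{\theta(o,(z,v_*))\;|\;z\in K_{v_*}\}$ is a group acting regularly on $K_{v_*}$. It also follows that the maps
$\sigma_\lambda=\theta(o,(y_*,\lambda v_*))$ normalize $N$, and that $\sigma_\lambda\sigma_\mu=\sigma_{\lambda\mu}$. Define
\[
a[\lambda]=\sigma_\lambda^{-1}a\,\sigma_\lambda,\qquad y\circ_va=\theta(o,(y,v))(ay_*).
\]
We have $\theta(o,(y\circ_va,v))=\theta(o,(y,v))\,a$, so $\circ_v$ is a regular right action. We have
$\theta(o,(y,\lambda v))=\theta(o,(y,v))\,\sigma_\lambda$, which gives (i). By (\ref{eq:cocycle}), the map in (ii) is $\theta(f,f')$.
\end{proof}

Put $a[0]=1$. For a linear form $\varphi$ on $F^2$, let $a[\varphi]$ denote the function $v\mapsto a[\varphi(v)]$.

\begin{definition}
Let $\cG$ denote the group of functions $F^2\to N$, under pointwise multiplication, generated by all the $a[\varphi]$. Define
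\[
Z=\{g(1,1)\;|\;g\in\cG,\ g(1,0)=g(0,1)=1\}.
\]
\end{definition}

Let $U$ be a $2$-dimensional subspace of $V$, identified with $F^2$ by a basis. A block $u$ lies {\em over} $U$ whenever it meets the
directions $K_v$ for $0\ne v\in U$. In this case let $f_u(v)$ denote its point in $K_v$. By Lemma~\ref{lem:N}, the moves of $u$ with
center $\ker\varphi$ are described by the functions $v\mapsto f_u(v)\circ_va[\varphi(v)]$, where $a\in N$. By Lemma~\ref{lem:moves},
the blocks over $U$ are described by exactly the functions
\begin{equation}\label{eq:blocks}
v\mapsto f_u(v)\circ_vg(v)\qquad(g\in\cG).
\end{equation}

\begin{lemma}\label{lem:Z}
The following {\rm (i)--(iii)} hold.
\begin{itemize}
\item[{\rm(i)}] $Z$ is a normal $F^*$-invariant subgroup of $N$, and $|Z|\le q$.
\item[{\rm(ii)}] $N/Z$ is a vector space over $F$, with scalar multiplication induced by $a\mapsto a[\lambda]$. Each $g\in\cG$ is linear
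modulo $Z$.
\item[{\rm(iii)}] Assume $|Z|=q$. If $g\in\cG$ equals $1$ at three pairwise independent vectors, then $g=1$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\cG$ is invariant under $GL_2(F)$, and $g(\lambda v)=g(v)[\lambda]$ for $g\in\cG$. So if $g$ equals $1$ at two independent
vectors, then all its values lie in $Z$. The functions with $g(1,0)=g(0,1)=1$ form a normal subgroup of $\cG$. By
(\ref{eq:blocks}) they describe the $q$ blocks through two given points. This gives (i) and (iii). Let $\varphi,\psi$ be the two
coordinate forms. The commutator of $a[\varphi]$ and $b[\psi]$ equals $1$ at $(1,0)$ and $(0,1)$, and so does
$a[\varphi+\psi](a[\varphi]a[\psi])^{-1}$. Therefore $N/Z$ is abelian, and $a[\lambda+\mu]\equiv a[\lambda]a[\mu]$ modulo $Z$. This gives (ii).
\end{proof}

Define
\[
H=\{a\in N\;|\;y\circ_va\sim y\},\qquad H_1=H\cup\{1\}.
\]
By Lemma~\ref{lem:N}, $H$ does not depend on $y$ or $v$, and $H$ is $F^*$-invariant. Moreover $H^{-1}=H$ and $|H|=\beta-1$. The edge
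$xy$ is bad exactly when $H_1$ is not a subgroup. When $v$ is fixed or irrelevant we write $y\circ a$ for $y\circ_va$.

\section{Exceptional neighbors}

In this section we show that bad edges force $x$ to have neighbors in $\cl(x)$. We use these neighbors to describe $H^2$.

\begin{lemma}\label{lem:E}
The set $E_x=M(x,y)\cap\G(x)\cap\cl(x)$ is the same for all generic neighbors $y$ of $x$. For such $y$ and $p\in E_x$, there is a unique vertex
$p_y\in\G(p,y)\cap\cl(y)$, and $p\mapsto p_y$ is a bijection $E_x\to E_y$. For a block $u$ with points $y,t$, the transport
$M(x,y)\to M(t,u)$ sends $p\mapsto p_t$. A rotation $\rho$ defined on $M(x,y)$ fixes $p$ and sends $p_y\mapsto p_{\rho(y)}$.
\end{lemma}

\begin{proof}
Let $p\in M(x,y)\cap\G(x)\cap\cl(x)$, and let $p'$ be its image in $M(t,u)$. Then $p'\in\G(p,t)\subseteq\cl(x,t)$ and $p'\in\cl(t,u)$.
Since $x,u$ are independent over $t$, we find $p'\in\cl(t)$. Also $p\notin\cl(t)$, since $x\in\G(p,t)$. So $p'$ is the only neighbor of $p$ in
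$\cl(t)$. By symmetry, the transport matches $M(x,y)\cap\G(x)\cap\cl(x)$ with $M(t,u)\cap\G(t)\cap\cl(t)$. Applying this twice, we see that
rotations fix $p$. Any two generic neighbors of $x$ are both independent of a third, so $E_x$ does not depend on $y$.
Since $M(x,y)=M(y,x)$, the transport also matches $E_y$ with $E_u$. So $\rho(p_y)$ lies in $E_{\rho(y)}$ and is adjacent to $p$.
\end{proof}

\begin{definition}
Let $p\in E_x$, let $y$ be a generic neighbor of $x$, and let $u\in\G(p,y)\setminus\{x\}$. The set $\G(x,u)\setminus\{p\}$ is called a {\em $p$-set}.
For $y\in K_v$ define $R_p=\{a\in N\;|\;y\circ_va\sim p_y\}$.
\end{definition}

Here $u\notin\cl(x)$, since $y\in\G(x,u)$. So $\partial(x,u)=2$ and the $p$-set has $q$ elements. It is contained in $K(x,y)$. Indeed, for $z$ in the
$p$-set we have $u\in\G(p,z)$ and $y\in\G(x,u)$. So $z$ is generic, $p\in M(x,z)$, and $M(x,z)=M(x,y)$.

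\begin{lemma}\label{lem:R}
The set $R_p$ does not depend on $y$ or $v$. It contains $1$ and is disjoint from $H$. Either $R_p=\{r[\lambda]\;|\;\lambda\in F\}$ for some
$r\notin Z$, or else $R_p=Z$ and $|Z|=q$.
\end{lemma}

\begin{proof}
The first assertion holds by Lemmas~\ref{lem:N} and~\ref{lem:E}. Hence $R_p$ is $F^*$-invariant. The set $y\circ R_p$ is the $p$-set of
$u=p_y$, so $|R_p|=q$. A common neighbor $z$ of $y$ and $p_y$ lies in $\cl(y)$. It is not adjacent to $x$, since $x\notin\cl(y)$. So
$R_p\cap H=\emptyset$. By Lemma~\ref{lem:Z}, $|Z|\le q$ and each $F^*$-orbit outside $Z$ has $q-1$ elements. The result follows.
\end{proof}

\begin{lemma}\label{lem:kite}
Let $y,z$ be adjacent generic neighbors of $x$, and let $u_0\in\G(y,z)\cap\G_2(x)$. Then $u_0$ has a neighbor in $E_x$.
\end{lemma}

\begin{proof}
We have $M(y,u_0)=M(x,y)$, so $u_0$ is a generic neighbor of $y$. Take $w\in\G(u_0)$ generic over $x,y,u_0$. Then $\partial(x,w)=3$, and $w$ is a block at $y$.
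Pick $u\in\G(y,w)\setminus\{u_0\}$. Then $u$ is generic over $x,y$, so $u$ is a block at $x$. The transport $M(y,u_0)\to M(u,w)$ sends $x$ to a
point $t$ of $u$. It sends $z$ to a move $u'$ of $u$ with center $K(x,t)$, and $u'\sim w$. Let $s$ be a point of $u$ other than $y,t$. The
rotation $y\mapsto s$ sends $z$ to a point of $u'$ that is adjacent to $s$. So the number $n=|\G(s)\cap C(x,w)|$ is positive. Note that
$s\notin\cl(x,u_0)$, so no neighbor of $s$ lies in $\G(x,u_0)$.

Each of the $n$ neighbors $s'$ of $s$ in $C(x,w)$ has $q+1$ neighbors in $C(w,x)$, all different from $u_0$. By Lemma~\ref{lem:bal}, these cannot be $(q+1)n$ distinct
vertices at distance $2$ from $s$. So one of them, say $u_1$, is adjacent to $s'$ and also to $s$ or to a second neighbor of $s$ in $C(x,w)$. Then
$u_1\in\cl(x,s)$, so $\delta(u_1/x)\le1$. On the other hand $\delta(u_1/x,u_0)=1$, since $w\in\G(u_0,u_1)$. So $u_0,u_1$ are independent over $x$. By
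Lemma~\ref{lem:count}, $u_1$ has a neighbor $p\in\G(x,u_0)$. By Lemma~\ref{lem:cl}(iii), $p\in\cl(x)$. Hence $p\in E_x$.
\end{proof}

\begin{lemma}\label{lem:label}
The following {\rm (i), (ii)} hold for $y\in K_v$.
\begin{itemize}
\item[{\rm(i)}] Each element of $\langle H\rangle\setminus H_1$ lies in $R_p$ for some $p\in E_x$.
\item[{\rm(ii)}] Let $1\ne a\in R_p$, and suppose $y$ and $y\circ a$ have $m$ common neighbors in $\G(x)$. Then some $p$-set in $K_v$ induces a subgraph
with a vertex of degree $m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We show that each vertex in the component of $y$ in $\G(x)$ is equal to $y$, or adjacent to $y$, or adjacent to a vertex of $E_y$.
Suppose $z$ has this property. Let $z'\in\G(x,z)$ with $\partial(y,z')=2$. If $z\sim y$, apply Lemma~\ref{lem:kite} at $y$, to the adjacent
neighbors $x,z$ and the vertex $z'$. Otherwise $z\sim p_y$ for some $p$, and $z\notin\cl(y)$ since $x\in\G(y,z)$. By Lemma~\ref{lem:count} applied to $y,p_y$ with $w=z$,
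the vertex $z'$ is adjacent to $p_y$ or to a vertex of $\G(y,p_y)\subseteq E_y$.

(ii) The set $\G(y,y\circ a)\setminus\{p_y\}$ is a $p_y$-set at $y$, in which $x$ has degree $m$. Apply a rotation at $y$ to a direction independent of
$K(y,x)$. Next apply a transport that sends $y\mapsto x$, and then a rotation at $x$ to the direction $K_v$. By Lemma~\ref{lem:E}, the composite sends $y\mapsto x$ and
$p_y\mapsto p$.
\end{proof}

\begin{lemma}\label{lem:shape}
Assume $R_p\ne Z$. Let $L\subseteq K_{v_0}$ be a $p$-set and $y\in L$. Write $L=y\circ_{v_0}B$ with $B\subseteq N$. Then there exists $g\in\cG$ such that
\[
g(1,0)=1,\qquad g(0,1)=r\in R_p\setminus\{1\},\qquad B=\{g(1,s)\;|\;s\in F\}.
\]
In particular $g(1,s)\equiv r[s]$ modulo $Z$.
\end{lemma}

\begin{proof}
First suppose that $B$ is a left translate of $R_p$. Then $B=r[\mu]^{-1}R_p$ for some $r\in R_p\setminus\{1\}$ and $\mu\in F$, and we take
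$g=r[\mu\varphi]^{-1}r[\mu\varphi+\psi]$, where $\varphi,\psi$ are the coordinate forms.

Write $L=\G(x,u_0)\setminus\{p\}$. By the above we may assume $u_0\ne p_y$. Then $p\in\G(p_y,u_0)$ and $x\in\G(p,y)$. So $u_0$ is a generic neighbor of $y$, and
$M(y,u_0)=M(x,y)$. Choose a $2$-dimensional subspace $U\ni v_0$ of $V$, a block $u_1$ over $U$ through $y$, and $w\in\G(u_0,u_1)\setminus\{y\}$. Then
$\partial(x,w)=3$, and $w$ is a block at $y$.

We claim that each $u\in\G(y,w)\setminus\{u_0\}$ is a block over $U$. Let $t\ne y$ be a point of $u_1$. At $y$, the blocks $t$ and $w$ both meet $K(y,x)$
and $K(y,u_1)$. By Lemma~\ref{lem:moves}, $u\in K(y,u_2)$ for some $u_2\in\G(y,t)\setminus\{x\}$. So $u$ is a move of a block over $U$, as claimed.

For such $u$, the transport $M(y,u_0)\to M(u,w)$ sends $x$ to a point $t_u$ of $u$. It sends $L$ to a set of moves of $u$ with center $K(x,t_u)$, all
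adjacent to $w$. It sends $p$ to $p_{t_u}$, which is also adjacent to $w$. Let $\varphi_u$ be the linear form on $U$ that vanishes on the direction of
$t_u$ and has $\varphi_u(v_0)=1$. We find that $C(x,w)$ contains $p$ and the sets
\begin{equation}\label{eq:parts}
t_u\circ R_p,\qquad\qquad f_u(v)\circ_vB\quad(v\in U,\ \varphi_u(v)=1).
\end{equation}
These are $q+1$ sets of size $q$, in distinct directions. Since $c_3=q^2+q+1$, they are the full intersections of $C(x,w)$ with these directions.

Pick distinct $u,u'\in\G(y,w)\setminus\{u_0\}$. If $t_u,t_{u'}$ have different directions, compare (\ref{eq:parts}) for $u$ and $u'$ in the
direction of $t_u$. This shows that $B$ is a left translate of $R_p$, and we are done.

Now suppose that $t_u,t_{u'}$ lie in the same direction $K_{v_1}$. They are distinct. For otherwise $u'\in\G(t_u,w)\subseteq M(u,w)$, whereas $u$ is the only neighbor of $y$ in
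$M(u,w)$. Use the basis $v_0,v_1$ of $U$, and define $g\in\cG$ by $f_{u'}(v)=f_u(v)\circ_vg(v)$. Then $g(1,0)=1$. By (\ref{eq:parts}),
$r=g(0,1)$ lies in $R_p\setminus\{1\}$, and $g(1,s)\in B$ for all $s\in F$. The elements $g(1,s)\equiv r[s]$ are distinct modulo $Z$, so they exhaust $B$.
\end{proof}

\section{The main results}

We continue with the ultraproduct $\G$. We need one more lemma.

\begin{lemma}\label{lem:last}
Let $a\in H^2\setminus(H_1\cup Z)$. Then $a$ is congruent modulo $Z$ to an element of $H$. Assume in addition that $|Z|=q$, and that distinct elements of $H$ are
incongruent modulo $Z$. Then $y$ and $y\circ a$ have exactly one common neighbor in $\G(x)$.
\end{lemma}

\begin{proof}
Let $m\ge1$ be the number of these common neighbors. By Lemma~\ref{lem:label}, $a\in R_p$ for some $p$, and some $p$-set has a vertex of degree $m$. We have
$R_p\ne Z$. Take $g,r$ as in Lemma~\ref{lem:shape} for this vertex. Then $g(1,s)\in H$ for $m$ values $s\ne0$. Since $H$ is $F^*$-invariant, some
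$h\in H$ is congruent to $r$. The first assertion follows, because $a\in r[F^*]$.

Under the additional assumptions, $g(1,s)=h[s]$ for the $m$ values of $s$. Let $\psi$ be the second coordinate form. The function $g\,h[\psi]^{-1}$ equals $1$ at
$(1,0)$ and at the $m$ vectors $(1,s)$. It is not $1$ at $(0,1)$, since $r\notin H$. By Lemma~\ref{lem:Z}(iii), $m=1$.
\end{proof}

\begin{theorem}\label{thm:nobad}
There exists $D_0\ge3$ such that a distance-regular graph with classical parameters $(D,q,0,\beta)$, $q\ge2$, $\beta\ge2$, $D\ge D_0$ has no bad edge.
\end{theorem}

\begin{proof}
Suppose not, and form $\G$ as in Section~4. By Lemma~\ref{lem:typ}(ii), choose a typical $x$ and a generic neighbor $y$ with $xy$ bad. Choose $V$ so that $K(x,y)$ is one of
its directions. Then $H^2\not\subseteq H_1$. Put $Z_0=Z\cap\langle H\rangle$.

\medskip\noindent{\em Case 1: $Z_0\subseteq H_1$.}
Let $h\in H\cap Z$. We claim that $y$ and $y\circ h$ have no common neighbor in $\G_2(x)$. Otherwise they lie in a common $p$-set, by Lemma~\ref{lem:kite}. If
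$R_p\ne Z$, this contradicts Lemma~\ref{lem:shape}. If $R_p=Z$, it contradicts $R_p\cap H=\emptyset$. So the claim holds, and $y$, $y\circ h$ have
$\beta-2$ common neighbors in $\G(x)$. This means that $hH_1=H_1$. Therefore $Z_0H_1=H_1$.

Pick $a\in H^2\setminus H_1$. Then $a\notin Z$. By Lemma~\ref{lem:last} there is $h\in H$ with $ah^{-1}\in Z_0$. Now $a\in H_1$, a contradiction.

\medskip\noindent{\em Case 2: $Z_0\not\subseteq H_1$.}
By Lemmas~\ref{lem:label}(i) and~\ref{lem:R}, there is $p\in E_x$ with $R_p=Z$. So $|Z|=q$ and $H\cap Z=\emptyset$. By Lemma~\ref{lem:last}, the image of $H_1$ in $N/Z$
is closed under addition, so it is a subspace. Hence $H_1Z$ is a subgroup, and $S=y\circ H_1Z$ induces a regular subgraph of valency $\beta-1$. The vertex $p_y\in\G_2(x)$ has
the $q$ neighbors $y\circ Z$ in $S$. By Lemma~\ref{lem:comp}, $|H_1Z|\ge q\beta$. Therefore the $\beta$ elements of $H_1$ are distinct modulo $Z$, and the whole of
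Lemma~\ref{lem:last} applies. Moreover $H^2\cap Z=\{1\}$.

Let $h\in H$. The elements $h^{-1}$ and $h[-1]$ of $H$ are congruent, so they are equal. Hence $h[\varphi+\psi](h[\varphi]h[\psi])^{-1}$ equals $1$ at
$(1,0)$, $(0,1)$ and $(1,-1)$, where $\varphi,\psi$ are the coordinate forms. By Lemma~\ref{lem:Z}(iii), $h[\lambda+\mu]=h[\lambda]h[\mu]$ for all $\lambda,\mu\in F$. Identify $H$ with $\G(x,y)$. We have shown
that each $F^*$-orbit on $H$ is a clique of size $q-1$.

By Lemma~\ref{lem:last}, two distinct nonadjacent vertices of $\G(x,y)$ have no common neighbor in $\G(x)$ other than $y$. So $H$ is a disjoint union of cliques, each a union of
orbits. There are at least two cliques, since $xy$ is bad. If one has size $m$, then $q-1\le m\le\beta-q$. So $H$ contains at least
$2m(\beta-1-m)\ge2(q-1)(\beta-q)$ ordered pairs $(h,h')$ of distinct nonadjacent vertices. By Lemma~\ref{lem:last}, the corresponding elements $h^{-1}h'$ are distinct. They
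lie in $H_1Z\setminus(H_1\cup Z)$, which has $(q-1)(\beta-1)$ elements. It follows that $\beta\le2q-1$. On the other hand, $H$ has at least two orbits, so the image of $H_1$ in
$N/Z$ has dimension at least $2$. Thus $\beta\ge q^2>2q-1$, a contradiction.
\end{proof}

We now return to finite graphs.

\begin{theorem}\label{thm:main}
Let $\G$ denote a non-bipartite distance-regular graph with classical parameters $(D,q,0,\beta)$, where $D\ge D_0$. Then $\G$ is a Hamming graph, a Doob graph, or a dual polar graph.
\end{theorem}

\begin{proof}
We have $\beta\ge2$. The integer $q$ is nonzero \cite[Proposition~6.2.1]{BCN} and $c_2=q+1$, so $q\ge1$. If $q=1$, then $\G$ has the intersection numbers of a Hamming graph. In this case $\G$ is a Hamming
graph or a Doob graph \cite{Egawa}. If $q\ge2$, apply Theorems~\ref{thm:nobad} and~\ref{thm:np}.
\end{proof}

\begin{corollary}
Let $D\ge D_0$, $q\ge2$ and $\beta\ne1$. There exists a distance-regular graph with classical parameters $(D,q,0,\beta)$ if and only if $q$ is a prime power and $\beta$ is an
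integer among $q^{1/2},q,q^{3/2},q^2$.
\end{corollary}

\begin{proof}
These are the parameters of the non-bipartite dual polar graphs \cite[Section~9.4]{BCN}.
\end{proof}

\section{The subconstituent algebra}

We finish with the second question from the introduction. In \cite{TZ} thinness is a hypothesis. For the graphs considered here with $q\ge2$, it follows from the
intersection numbers.

\begin{corollary}
Let $\G$ be as in Theorem~{\rm\ref{thm:main}}, with $q\ge2$. Let $T$ denote the subconstituent algebra of $\G$ with respect to any vertex. Then every irreducible $T$-module is thin.
Moreover there is an algebra homomorphism $U_{\sqrt q}(\mathfrak{sl}_2)\to T$ whose image, together with the center of $T$, generates $T$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $\G$ is a dual polar graph. For these graphs the first assertion is in \cite[Part~III, Example~6.1]{Talg}, and the second is due to Worawannotai \cite{Wor}.
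\end{proof}

\end{document}
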